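\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\ee{\mathrm{e}}
\newcommand\Fun{F_{\mathrm{un}}}
\newcommand\Fh{F_{\mathrm{head}}}
\newcommand\Fi{F_{\mathrm{irr}}}
\newcommand\Ft{F_{\mathrm{tail}}}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\title[Limit theorems for self-avoiding walks]
{Regeneration and limit theorems for self-avoiding walks on acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an acylindrically hyperbolic group and let $X$ be a locally finite graph on which $\Gamma$ acts properly and transitively, for instance any Cayley graph with respect to a finite generating set.
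We prove that the number of self-avoiding walks of length $n$ in $X$ is $A\mu^n$, up to an exponentially small relative error.
We then show that the uniform self-avoiding walk converges to an infinite walk made of independent pieces, and that its distance to the origin satisfies a law of large numbers and an invariance principle, with positive variance unless $X$ is a tree.
These results come from a regeneration structure whose generating function converges beyond the critical point.
We obtain it by adapting a gluing argument that Dussaule and Gekhtman used for Green functions at the spectral radius.
In particular, our results hold for all non-elementary hyperbolic groups and all regular tilings of the hyperbolic plane.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Self-avoiding walks and their limits}
Let $X$ be an infinite, connected, locally finite and vertex-transitive graph, without loops or multiple edges.
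We identify $X$ with its vertex set, write $d$ for the graph distance and fix an origin $o$.
A \textit{self-avoiding walk} of length $n$ is a path $(\omega_0,\dots,\omega_n)$ whose vertices are distinct.
Let $c_n$ be the number of such walks starting at $o$ and let $\PP_n$ be the uniform measure on them.
Since $c_{n+m}\leq c_nc_m$, the \textit{connective constant}
$$\mu=\lim_{n\to\infty}c_n^{1/n}\geq 1$$
exists and $c_n\geq \mu^n$.
The \textit{critical point} is $z_c=1/\mu$.

Unlike the laws of a random walk, the measures $\PP_n$ are not consistent.
This leads to three classical problems, see \cite{MadrasSlade}.
\begin{enumerate}
\item Find the exact asymptotics of $c_n$. Even the convergence of $c_{n+1}/c_n$ does not follow from submultiplicativity.
\item Decide whether $\PP_n$ converges to a measure on infinite walks.
\item Find the asymptotic law of $d(o,\omega_n)$ under $\PP_n$.
\end{enumerate}

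We review what is known.
In $\Z^d$, $d\geq 5$, all three problems were solved with the lace expansion, see Hara and Slade \cite{HaraSlade} and \cite{MadrasSlade}.
In every dimension, Kesten \cite{Kesten} proved that $c_{n+2}/c_n$ converges and introduced the decomposition into irreducible bridges, which yields an infinite walk in a half-space \cite{LSW}.

Graphs with several ends can be studied through their finite cuts.
This was done by Alm and Janson \cite{AlmJanson} for one-dimensional lattices and by Gilch and M\"uller \cite{GilchMuller} for free products.
Lehner, Lindorfer and Panagiotis \cite{LLP} treated transitive graphs with infinitely many ends.
They proved ballisticity and, when no end is fixed, obtained asymptotics of $c_n$ along arithmetic progressions.

For one-ended non-amenable graphs, the available results give orders of magnitude.
The bound $c_n\leq C\mu^n$ and a linear lower bound on $d(o,\omega_n)$ were proved by Nachmias and Peres \cite{NachmiasPeres} in large girth, and by Hutchcroft \cite{HutchcroftSAW} in the presence of a transitive non-unimodular group.
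Regular tilings of the hyperbolic plane were studied by Madras and Wu \cite{MadrasWu}, Benjamini \cite{Benjamini} and Panagiotis \cite{Panagiotis}.
The last paper shows that the walk is ballistic on all of them and that $c_n\leq C\mu^n$ on all but two.
We are not aware of a solution to any of the three problems on a one-ended Gromov-hyperbolic graph.

\subsection{Self-avoiding walks on acylindrically hyperbolic groups}
Throughout the paper, $\Gamma$ is an acylindrically hyperbolic group acting on $X$ by automorphisms, transitively on vertices and with finite stabilizers.
We then call $X$ a \textit{$\Gamma$-graph}.
This covers every locally finite Cayley graph of a non-elementary hyperbolic or relatively hyperbolic group, of the mapping class group of a closed surface of genus at least 2, or of $\mathrm{Out}(F_n)$, $n\geq 2$, see \cite{Osin}.
It also covers every regular tiling of the hyperbolic plane.
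We solve the three problems for all these graphs.

\begin{theorem}\label{thmcounting}
Let $X$ be a $\Gamma$-graph, with $\Gamma$ acylindrically hyperbolic.
There exist $A\geq 1$ and $\kappa>0$ such that
$$c_n=A\mu^n\big(1+O(\ee^{-\kappa n})\big).$$
In particular, $c_{n+1}/c_n$ converges to $\mu$.
\end{theorem}

The measures $\PP_n$ converge in a strong sense: only the last few steps feel the value of $n$.

\begin{theorem}\label{thminfinite}
Let $X$ be a $\Gamma$-graph, with $\Gamma$ acylindrically hyperbolic.
There exist a probability measure $\PP_\infty$ on infinite self-avoiding walks and $C,\kappa>0$ such that for all $0\leq w\leq n$, the laws of $(\omega_0,\dots,\omega_{n-w})$ under $\PP_n$ and under $\PP_\infty$ are at total variation distance at most $C\ee^{-\kappa w}$.
Under $\PP_\infty$, the walk consists of an initial piece followed by translates of i.i.d.\ pieces, whose lengths all have an exponential moment.
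\end{theorem}

We also identify the speed and the fluctuations.

\begin{theorem}\label{thmCLT}
Let $X$ be a $\Gamma$-graph, with $\Gamma$ acylindrically hyperbolic.
There exist $v\in(0,1]$ and $\sigma\geq 0$ such that under $\PP_n$, the process
$$\left(\frac{d(o,\omega_{\lfloor nt\rfloor})-vnt}{\sqrt n}\right)_{t\in[0,1]}$$
converges in law to $\sigma$ times a standard Brownian motion.
If $X$ is not a tree, then $v<1$ and $\sigma>0$.
\end{theorem}

Our hypothesis excludes direct products such as $F_2\times\Z$, and we do not address general non-amenable graphs.

\subsection{Cut times beyond the critical point}
Our starting point is the work of Dussaule and Gekhtman \cite{DG} on random walks on relatively hyperbolic groups.
Extending results of Gou\"ezel \cite{Gouezel}, they show that the Green function is coarsely multiplicative at transition points, up to and including the critical parameter.
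What happens at this parameter then depends on the excursions between transition points.
The good case, which they call spectral non-degeneracy, is the one where these excursions are still subcritical.
To bound the excursions, they glue $m$ of them with Yang's Extension Lemma \cite{Yang}, at a cost $C^m$, and compare the result with a sum which is finite below the critical parameter \cite[Propositions~3.1 and~6.3]{DG}.

For self-avoiding walks, the role of transition points is played by \textit{cut times}.
Informally, these are the times at which the walk follows a translate of a fixed geodesic segment, with its past in a half-space behind the segment and its future in a half-space in front of it, see Definition~\ref{defcut}.
The counting is exactly multiplicative at such times.
The following result is the analogue of spectral non-degeneracy, and the three theorems above are derived from it.

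\begin{theorem}\label{thmgap}
Let $a_n$ be the number of self-avoiding walks of length $n$ from $o$ with at most two cut times.
There exist $C,\kappa>0$ such that $a_n\leq C\ee^{-\kappa n}\mu^n$.
\end{theorem}

We run the gluing argument with $m$ proportional to $n$.
Two difficulties have no counterpart for Green functions.
First, the endpoint of a self-avoiding walk may be trapped, so that nothing can be glued to it.
We thus cut walks only at vertices which are close to an empty half-space, and we show that a positive proportion of the vertices have this property.
Second, the gluing is far from injective when the pieces have many cut times of their own.
We show that in this case it is exponentially unlikely that all these cut times are absent from the original walk.

Several ingredients are inspired by earlier work.
The abundance of empty half-spaces goes back to Benjamini and Eldan \cite{BenjaminiEldan}.
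It was used for self-avoiding walks in \cite{Benjamini}, and for percolation by Hutchcroft \cite{HutchcroftPerc} and by Choi and Seo \cite{ChoiSeo}, who proved it for acylindrically hyperbolic groups.
We prove the version we need.
The renewal formalism is Kesten's \cite{Kesten}, and Theorem~\ref{thmgap} resembles the separation of masses known in $\Z^d$ below the critical point \cite{ChayesChayes,Ioffe}.
The proof of Proposition~\ref{propsurvival} borrows from Gou\"ezel's pivotal times \cite{GouezelPivot}.
The passage from deviation inequalities to a central limit theorem follows Mathieu and Sisto \cite{MathieuSisto}.

\subsection{Organization of the paper}
Section~\ref{Sectiongeometry} contains the geometry.
We construct a height function and a periodic geodesic, and we show that every finite set has many translates of this geodesic lying just outside it.

\medskip
In Section~\ref{Sectioncut}, we define cut times and decompose walks into irreducible bridges.
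Section~\ref{Sectiongap} contains the proof of Theorem~\ref{thmgap}.

\medskip
In Section~\ref{Sectioninfinite}, we show that the decomposition is aperiodic and deduce Theorems~\ref{thmcounting} and~\ref{thminfinite}.
Theorem~\ref{thmCLT} is proved in Section~\ref{SectionCLT}.
The letters $C$ and $\kappa$ denote positive constants which may change from line to line.

\section{Acylindrically hyperbolic groups and heights}\label{Sectiongeometry}
\subsection{Some background on projections}
A group is \textit{acylindrically hyperbolic} if it admits a non-elementary acylindrical action on a Gromov-hyperbolic geodesic space \cite{Osin}.
We only use this property through the following known statement.

\begin{theorem}[\cite{DGO,BBF,BBFS}]\label{thmprojections}
There exist a subgroup $H<\Gamma$ of infinite index, a surjective homomorphism $\chi:H\to\Z$ with finite kernel, a constant $\theta_0$ and, for distinct cosets $Y,Z\in\Gamma/H$, non-empty sets $\pi_Y(Z)\subset Y$ with $\pi_{gY}(gZ)=g\pi_Y(Z)$, such that
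$$d_Y(Z,W)=\sup\big\{|\chi(a^{-1}a')| : a,a'\in\pi_Y(Z)\cup\pi_Y(W)\big\}$$
has the following properties.
\begin{enumerate}
\item[(P0)] $d_Y(Z,Z)\leq\theta_0$.
\item[(P1)] If $d_Y(Z,W)>\theta_0$, then $\pi_Z(W)=\pi_Z(Y)$.
\item[(P2)] Given $Z,W$, only finitely many $Y\neq Z,W$ satisfy $d_Y(Z,W)>\theta_0$.
\end{enumerate}
\end{theorem}

Indeed, $\Gamma$ has a hyperbolically embedded subgroup $H$ which is the direct product of $\Z$ and a finite group \cite[Theorem~6.14]{DGO}.
It is the elementary closure of a loxodromic WPD element, by \cite[Theorem~1.4]{Osin} and almost malnormality \cite[Proposition~4.33]{DGO}.
The nearest point projections between the translates of its axis, pulled back to the cosets by an orbit map, satisfy the projection axioms of \cite[Theorem~H]{BBF}.
By \cite[Theorem~4.1, Lemma~4.13]{BBFS}, they can be perturbed equivariantly so that the equality in (P1) holds.
This exact equality will be essential.

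\subsection{Heights and lines}
We turn these projections into a function on $X$.
The model is a free product $\Z*\Gamma'$, where the height of a reduced word is the exponent of its initial $\Z$-syllable.

\begin{proposition}\label{propheight}
There exist functions $h:X\to\Z$ and $p:\Gamma\setminus H\to\Z$ and an integer $\theta\geq1$ with the following properties.
\begin{enumerate}
\item[(H1)] $h(ax)=\chi(a)+h(x)$ for $a\in H$.
\item[(H2)] $|h(x)-h(y)|\leq\theta\, d(x,y)$.
\item[(H3)] If $g\notin H$ and $|h(x)-p(g^{-1})|>\theta$, then $h(gx)=p(g)$.
\item[(H4)] If $g\notin H$, then $|h(go)-p(g)|\leq\theta$.
\item[(H5)] For every $L$, there exists $D$ such that if $d(x,y)\leq L$ and $|h(x)-h(y)|>\theta$, then $d(x,Ho)\leq D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $p(g)=\min\chi(\pi_H(gH))$ for $g\notin H$ and $p=\chi$ on $H$.
Then $p(ag)=\chi(a)+p(g)$ for $a\in H$.
We make two observations.

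First, if $g\notin H$ and $|p(y)-p(g^{-1})|>\theta_0$, then $p(gy)=p(g)$.
This is clear if $y\in H$.
Otherwise $d_H(yH,g^{-1}H)>\theta_0$, so $\pi_{g^{-1}H}(yH)=\pi_{g^{-1}H}(H)$ by (P1), and we translate this equality by $g$.

Second, fix $y\in\Gamma$.
The difference $p(gy)-p(g)$ only depends on $Hg$.
By (P2), its absolute value exceeds $\theta_0$ for only finitely many cosets $Hg$.
In particular, it is bounded in $g$.

Now let $h(x)=\min\{p(g):go=x\}$.
Property (H1) is clear.
The second observation, applied to the finitely many $y$ fixing $o$, gives $|h(go)-p(g)|\leq C_0$ for all $g$.
Take $\theta\geq\theta_0+2C_0$.
Then (H4) holds, and (H3) follows from the first observation.
Finally, (H2) and (H5) follow from the second observation applied to the finitely many $y$ with $d(o,yo)\leq 1$, respectively $d(o,yo)\leq L$, after increasing $\theta$.
\end{proof}

We write $h_g(x)=h(g^{-1}x)$.
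If $gH=g'H$, then $h_g-h_{g'}$ is constant.
If $gH\neq g'H$, then (H3) reads
\begin{equation}\label{eqkey}
|h_{g'}(x)-p(g'^{-1}g)|>\theta\quad\Longrightarrow\quad h_g(x)=p(g^{-1}g').
\end{equation}

For hyperbolic groups, the next lemma is due to Delzant \cite{Delzant}.

\begin{lemma}\label{lemmaaxis}
There exist $f\in H$ with $\chi(f)\geq1$, an integer $\ell\geq1$ and a bi-infinite geodesic $(\gamma_t)_{t\in\Z}$ such that $f\gamma_t=\gamma_{t+\ell}$ for all $t$.
\end{lemma}

\begin{proof}
Choose $f_0\in H$ with $\chi(f_0)=1$.
Let $O=\langle f_0\rangle o$, $C_0=d(o,f_0o)$ and $L=2C_0\theta$.
By (H5), there exists $D$ such that $|h(x)-h(y)|\leq\theta$ whenever $d(x,y)\leq L$ and $d(x,O)>D$.
Consider a geodesic of length $m$ whose endpoints $x,y$ are its only vertices within distance $D$ of $O$.
Then $|h(x)-h(y)|\leq\theta(m/L+3)$, whereas $m\leq C_0|h(x)-h(y)|+C$.
Hence $m$ is bounded.
It follows that all geodesics joining two points of $O$ lie in a fixed bounded neighborhood $W$ of $O$.

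The group $\langle f_0\rangle$ acts freely on $W$.
Let $n_0\geq C_0$ be larger than the number of orbits.
Let $\tau'$ be the minimum of $m/j$ over paths in $W$ of length $m\leq n_0$ from some vertex $x$ to $f_0^jx$, $j\geq1$.
Any path in $W$ from a vertex $x$ to $f_0^jx$, $j\in\Z$, has length at least $j\tau'$.
This follows by induction on the length: if it exceeds $n_0$, remove a subpath of length at most $n_0$ joining two vertices of the same orbit, and translate the remainder.
Thus $\tau'\leq\tau=\lim d(o,f_0^no)/n$.

Take a path realizing $\tau'$, of length $\ell$, from $x$ to $fx$ with $f=f_0^j$.
By subadditivity, $d(x,f^nx)\geq nj\tau\geq n\ell$ for all $n\geq 1$.
So the translates of this path under $\langle f\rangle$ form a geodesic.
\end{proof}

We move the origin to $\gamma_0$, add the same constant to $h$ and $p$ so that $h(o)=0$, and increase $\theta$ so that Proposition~\ref{propheight} still holds.
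We set $\lambda=\chi(f)$, so that
$$h(\gamma_{t+\ell})=h(\gamma_t)+\lambda,\qquad h_{gf^j}=h_g-j\lambda.$$
A \textit{line} is a translate $g\gamma$.
If $gH\neq g'H$, then by~(\ref{eqkey}), $h_g$ is constant on $g'\gamma$ outside a finite set, hence bounded on $g'\gamma$.

\begin{lemma}\label{lemmadisjointline}
Given finitely many lines, there is a line disjoint from all of them.
\end{lemma}

\begin{proof}
Since $H$ has infinite index, there exists $g$ such that $h_g$ is bounded on the given lines.
For $a\notin H$, we have $h_g\geq j\lambda-C$ on $gf^ja\gamma$, and we take $j$ large.
\end{proof}

\subsection{Exposed lines}
We now prove the geometric statement which makes surgery possible.

\begin{proposition}\label{propexposed}
There exist $c,D>0$ such that for every finite non-empty $A\subset X$, there is a set $\mathcal F\subset\Gamma$ with $|\mathcal F|\geq c|A|$ and the following properties.
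\begin{enumerate}[a)]
\item The lines $g\gamma$, $g\in\mathcal F$, are pairwise disjoint and disjoint from $A$.
\item For $g\in\mathcal F$, we have $d(go,A)\leq D$, and $|h_g|\leq D$ on $A$ and on all the lines $g'\gamma$, $g'\in\mathcal F\setminus\{g\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $a\notin H$.
By~(\ref{eqkey}), $\min(h,h_a)$ is bounded above.
So for a fixed large $j$, every vertex $y$ satisfies $h_g(y)\leq-3\theta$ for $g=f^j$ or for $g=af^j$.
Translating, we find for each $x\in A$ an element $g_x$ with $d(x,g_xo)\leq D_0$ and $h_{g_x}(o)\leq-3\theta$, where $D_0$ is a constant.

Let $\mathcal G$ consist of the elements $g_x$ and $g_xf$, $x\in A$, where we keep only one element in each left coset of $\ker\chi$.
Let $\mathcal Y=\{gH:g\in\mathcal G\}$.
Then $|\mathcal G|\geq|A|/C$ and $|\mathcal G|\geq2|\mathcal Y|$.
For $g\in\mathcal G$ and $Y\in\mathcal Y$, set
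$$\Lambda_g=\{h_g=0\},\qquad Z_Y=\bigcup_{g\in\mathcal G\cap Y}\{h_g\geq0\}.$$
If $g\neq g'\in\mathcal G$ are in the same coset of $H$, then $\Lambda_g\cap\Lambda_{g'}=\emptyset$.
If they are not, we claim that
\begin{equation}\label{eqlaminar}
h_g\text{ is constant on }Z_{g'H}\quad\text{or}\quad h_{g'}\text{ is constant on }Z_{gH}.
\end{equation}
We may assume that $Z_{gH}=\{h_g\geq0\}$ and $Z_{g'H}=\{h_{g'}\geq0\}$.
If $p(g'^{-1}g)<-\theta$ or $p(g^{-1}g')<-\theta$, the claim follows from~(\ref{eqkey}).
Otherwise, since $h_{g'}(o)\leq-3\theta$, (\ref{eqkey}) gives $h_g(o)=p(g^{-1}g')\geq-\theta$, which is false.

Call $g\in\mathcal G$ \textit{occupied} if $\Lambda_g$ contains some $Z_Y$, and \textit{free} otherwise.
To an occupied $g$, assign a coset $Y$ for which $Z_Y\subset\Lambda_g$ is maximal under inclusion.
This assignment is injective.
Indeed, if $g\neq g'$ are both assigned $Y$, then $\Lambda_g$ meets $\Lambda_{g'}$.
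By~(\ref{eqlaminar}), up to exchanging $g$ and $g'$, we get $Z_Y\subset\Lambda_{g'}\subsetneq Z_{g'H}\subset\Lambda_g$, contradicting maximality.
Hence at least half of the elements of $\mathcal G$ are free.

By~(\ref{eqlaminar}), the sets $\Lambda_g$, $g$ free, are pairwise disjoint.
Moreover, if $g$ is free and $x\in A$, then either $\Lambda_g$ is disjoint from $Z_{g_xH}$ or $h_{g_x}$ is constant on $\Lambda_g$.
In both cases, $\Lambda_g$ does not contain both $g_xo$ and $g_xfo$.
So it does not contain the ball of radius $D_1=D_0+\ell$ around $x$.

It remains to find a line deep inside $\{h=0\}$.
By~(\ref{eqkey}), $h$ is constant on $\{h_a>C\}$.
Multiplying $a$ on the left by an element of $H$, we may assume that this constant is $0$.
For $M$ large, the $D_1$-neighborhood of $W=\{h_a\geq M\}$ lies in $\{h=0\}$.
Let $u=af^ja$.
For $j$ large, $u\gamma\subset W$, and $p(a^{-1}u)>M+\theta$ by (H4).
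By~(\ref{eqkey}), $h_u$ is then constant outside $W$.
Note that $W$ and $u$ do not depend on $A$.
The sets $gW$, $g$ free, are pairwise disjoint and disjoint from $A$, so we can take $\mathcal F=\{gu:g\text{ free}\}$.
\end{proof}

\section{Cut times and bridges}\label{Sectioncut}
In this section, we construct the regeneration structure and establish its a priori properties at $z_c$.

\subsection{Cut times}
Let $X^+=\{h\geq3\theta\}$ and $X^-=\{h\leq-3\theta\}$.

\begin{lemma}\label{lemmaorder}
If $g'o\in gX^+$ and $go\in g'X^-$, then $\{h_{g'}\geq0\}\subset gX^+$ and $\{h_g\leq0\}\subset g'X^-$.
\end{lemma}

\begin{proof}
If $gH=g'H$, then $h_g-h_{g'}=h_g(g'o)\geq3\theta$ and we are done.
Otherwise, $p(g'^{-1}g)\leq-2\theta$ by (H4).
By~(\ref{eqkey}), $h_g$ is constant on $\{h_{g'}\geq0\}$, and this set contains $g'o$.
The second inclusion is symmetric.
\end{proof}

Fix $N_0\geq 1$ such that $\gamma_t\in X^+$ and $\gamma_{-t}\in X^-$ for $t\geq N_0$.
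Then fix $N\geq N_0$ such that for $0\leq j<N_0$ and $a\in\Gamma$,
\begin{equation}\label{eqoverlap}
a\gamma_s=\gamma_{s+j}\ \text{ for }-N\leq s\leq N-j\quad\Longrightarrow\quad a\in H\text{ and }\chi(a)=j\lambda/\ell.
\end{equation}
This is possible because only finitely many pairs $(a,j)$ satisfy $a\gamma_0=\gamma_j$.
For $N$ large, the hypothesis thus forces $a\gamma_s=\gamma_{s+j}$ for all $s$.
Then $h$ is unbounded on $a\gamma$, so $a\in H$, and $\chi(a)=h(\gamma_{s+j})-h(\gamma_s)$ for all $s$, which gives its value.
In particular, the pointwise stabilizer $K$ of $\gamma[-N,N]$ is contained in $\ker\chi$, so it preserves $h$.

\begin{definition}\label{defcut}
Let $\omega$ be a path indexed by an interval of $\Z$.
A \textit{frame} at time $t$ is an element $g$ such that $\omega_{t+s}$ is defined and equal to $g\gamma_s$ for all $|s|\leq N$.
We call $t$ a \textit{cut time} if there is a frame $g$ at time $t$ and
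$$\omega_u\in gX^-\text{ for all }u\leq t-N_0,\qquad\omega_u\in gX^+\text{ for all }u\geq t+N_0.$$
\end{definition}

A frame is unique up to right multiplication by $K$, so its choice is irrelevant here.

\begin{lemma}\label{lemmanested}
If $s<t$ are cut times with frames $g,g'$, then $g'X^+\subset gX^+$ and $gX^-\subset g'X^-$.
\end{lemma}

\begin{proof}
If $t-s\geq N_0$, apply Lemma~\ref{lemmaorder}.
Otherwise, (\ref{eqoverlap}) shows that $h_g-h_{g'}$ is a positive constant.
\end{proof}

\begin{lemma}\label{lemmagluing}
Let $\omega$ be a path with a frame at time $t$.
Let $\omega'$ and $\omega''$ be its restrictions to times $u\leq t+N$ and $u\geq t-N$.
Then $\omega$ is self-avoiding with cut time $t$ if and only if both $\omega'$ and $\omega''$ are.
In this case, the cut times of $\omega$ are those of $\omega'$ together with those of $\omega''$.
\end{lemma}

\begin{proof}
The first statement holds because $X^+$ and $X^-$ are disjoint.
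A cut time of $\omega$ is clearly a cut time of $\omega'$ or of $\omega''$.
Conversely, let $s<t$ be a cut time of $\omega'$, with frame $g$, and let $g'$ be a frame at $t$.
The vertices of $\omega$ after time $t+N$ lie in $g'X^+$, which is contained in $gX^+$ by Lemma~\ref{lemmanested}.
So $s$ is a cut time of $\omega$.
The case of $\omega''$ is symmetric.
\end{proof}

Call a bi-infinite self-avoiding path $\zeta$ \textit{standard} if there exist $g,g'\in\Gamma$ and $\phi,\phi'\in\Z$ such that $\zeta_t=g\gamma_{t+\phi}$ for $t$ near $-\infty$ and $\zeta_t=g'\gamma_{t+\phi'}$ for $t$ near $+\infty$.

\begin{lemma}\label{lemmastandard}
With these notations, for all large enough $j$, the times $-j\ell-\phi$ and $j\ell-\phi'$ are cut times of $\zeta$, with frames $gf^{-j}$ and $g'f^j$.
\end{lemma}

\begin{proof}
Along the positive end of $\zeta$, the function $h_g$ is bounded if $gH\neq g'H$ and tends to $+\infty$ otherwise.
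So the part of $\zeta$ after its initial stretch along $g\gamma$ lies in $gf^{-j}X^+$ for large $j$.
The other end is symmetric.
\end{proof}

\subsection{Decomposition into irreducible bridges}
We use three kinds of self-avoiding pieces.
In each case, the integer $m$ is called the length of the piece and is denoted by $|\cdot|$.
\begin{enumerate}
\item A \textit{bridge} is indexed by $[-N,m+N]$, $m\geq1$, has frame $e$ at time $0$, and has $0$ and $m$ as cut times.
It is \textit{irreducible} if it has no other cut time.
\item A \textit{head} is indexed by $[0,m+N]$, starts at $o$, and has $m$ as its only cut time.
\item A \textit{tail} is indexed by $[-N,m]$, has frame $e$ at time $0$, and has $0$ as its only cut time.
\end{enumerate}
For each head or irreducible bridge $\beta$, we choose a frame $g(\beta)$ at time $|\beta|$, which we call its \textit{increment}.
We concatenate pieces $\beta_1,\beta_2,\dots$ by superposing the paths $g(\beta_1)\cdots g(\beta_{i-1})\beta_i$, consecutive ones overlapping along $2N$ edges.

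By Lemma~\ref{lemmagluing}, concatenation is a bijection from non-empty finite sequences of irreducible bridges to bridges.
It is also a bijection from sequences made of a head, any number of irreducible bridges and a tail, to self-avoiding walks from $o$ having a cut time.
Lengths add up.
Let $\Fh$, $\Fi$, $\Ft$ and $\Fun$ be the generating functions by length of heads, irreducible bridges, tails, and self-avoiding walks from $o$ without cut times.
Then
\begin{equation}\label{eqrenewal}
\sum_{n\geq0}c_nz^n=\Fun(z)+\frac{\Fh(z)\Ft(z)}{1-\Fi(z)}.
\end{equation}
There are at most $c_{m+2N}$ bridges of length $m$, so $\sum_r\Fi(z)^r$ is finite for $z<z_c$.
Letting $z$ increase to $z_c$, we get the a priori bound
\begin{equation}\label{eqapriori}
0<\Fi(z_c)\leq1.
\end{equation}
We define a probability measure on irreducible bridges by $\nu(\beta)=z_c^{|\beta|}/\Fi(z_c)$.
The next lemma replaces the Extension Lemma.

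\begin{lemma}\label{lemmaextension}
Let $g_1,g_2,\dots$ be the increments of i.i.d.\ bridges of law $\nu$.
There exist $C,\kappa_0>0$ such that for all $y\in X$ and $T\geq1$,
$$\PP\big(g_1\cdots g_Ty\notin X^+\big)\leq C\ee^{-\kappa_0T},\qquad\PP\big((g_1\cdots g_T)^{-1}y\notin X^-\big)\leq C\ee^{-\kappa_0T}.$$
\end{lemma}

\begin{proof}
Fix $a\notin H$.
Since $h$ is bounded on $a\gamma$, some negative half of $\gamma$ is disjoint from $a\gamma$.
A shortest path between these two sets yields a standard path which begins along $\gamma$ and ends along $a\gamma$.
By Lemma~\ref{lemmastandard}, for every large $j$, there is a bridge for which the product $b_j$ of the increments of the irreducible factors lies in $f^jaf^jK$.
By (H1) and (H3),
\begin{align*}
h(b_jy)&=j\lambda+p(a)&&\text{unless }|h(y)+j\lambda-p(a^{-1})|\leq\theta,\\
h(b_j^{-1}y)&=-j\lambda+p(a^{-1})&&\text{unless }|h(y)-j\lambda-p(a)|\leq\theta.
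\end{align*}
Fix $j$ large and $j'=j+2\theta+1$.
For every $y$, one of $b_jy,b_{j'}y$ lies in $X^+$ and one of $b_j^{-1}y,b_{j'}^{-1}y$ lies in $X^-$.

By Lemma~\ref{lemmanested}, every increment $g$ satisfies $gX^+\subset X^+$ and $g^{-1}X^-\subset X^-$.
Hence there exist $r$ and $\alpha>0$ such that for every $y$, both $g_1\cdots g_ry\in X^+$ and $(g_1\cdots g_r)^{-1}y\in X^-$ have probability at least $\alpha$.
Apply this to successive groups of $r$ increments, from the right for the first inequality and from the left for the second.
\end{proof}

\section{Exponential rarity of walks with few cut times}\label{Sectiongap}
We prove Theorem~\ref{thmgap} in this section.

\subsection{Cutting a walk into bridges}
We first attach short paths to a walk at many places.

\begin{lemma}\label{lemmasites}
There exist $c\in(0,1)$ and integers $M,L$ such that every self-avoiding walk $\omega$ of length $n$ has a set of at least $cn$ times, called \textit{sites}, with the following property.
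To each site $t$ are attached $g_t\in\Gamma$ and two paths $\alpha_t^\pm$ of length at most $L$.
The path $\alpha_t^-$ begins with $g_tf^{-M}\gamma[-N,N]$ and ends at $\omega_t$.
The path $\alpha_t^+$ begins at $\omega_t$ and ends with $g_tf^M\gamma[-N,N]$.
For any two sites $s<t$, the path made of $\alpha_s^-$, $\omega[s,t]$ and $\alpha_t^+$ is the translate of a bridge by $g_sf^{-M}$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{propexposed} to the set $A$ of vertices of $\omega$.
For $g\in\mathcal F$, let $\xi_g$ be a shortest path from $A$ to $g\gamma$, going from $\omega_t$ to $g\gamma_j$.
Its length is at most $D$.
Set $D'=D+\theta D$.
Then $|h_g|\leq D'$ on $A$, on all the paths $\xi_{g'}$, $g'\in\mathcal F$, and on the lines $g'\gamma$, $g'\in\mathcal F\setminus\{g\}$.
In particular, $|j|\leq j_0$ for a constant $j_0$.

Choose $M$ with $M\lambda\geq D'+3\theta$ and $M\ell\geq j_0+N$.
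Let $\alpha^+$ be $\xi_g$ followed by $g\gamma[j,M\ell+N]$.
Let $\alpha^-$ be $g\gamma[-M\ell-N,j]$ followed by the reverse of $\xi_g$.
These paths are self-avoiding, meet $A$ only at $\omega_t$, and have length at most a constant $L$.
They both contain $g\gamma_j$, so they stay within a bounded distance of $go$.
Since the action is proper, we can keep a fixed positive proportion of $\mathcal F$ so that the paths attached to distinct elements are disjoint.
The corresponding times $t$ are the sites.

For two sites $s<t$, the path in the statement is self-avoiding.
Every vertex where $|h_g|\leq D'$ lies in $gf^{-M}X^+$ and in $gf^MX^-$.
So the centers of its initial and final translates of $\gamma[-N,N]$ are cut times.
\end{proof}

We fix such data for every walk.
Let $\omega$ be one of the $a_n$ walks of Theorem~\ref{thmgap} and choose $m+1$ sites $t_0<\dots<t_m$, $m\geq 1$.
Write $g_i^-=g_{t_i}f^{-M}$.
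Lemma~\ref{lemmasites} turns $\omega[t_{i-1},t_i]$ into a path $g_{i-1}^-B_i$, where $B_i$ is a bridge.
Let $r_i\geq1$ be the number of irreducible factors of $B_i$ and let $P_i$ be the product of their increments.
Since $g_{i-1}^-P_i\in g_{t_i}f^MK$, we have
\begin{equation}\label{eqjunction}
g_i^-=g_{i-1}^-P_iJ_i,\qquad\text{with }J_i\in Kf^{-2M}.
\end{equation}
Let $\beta_1,\dots,\beta_R$ be the factors of $B_1,\dots,B_m$ in order, where $R=\sum r_i$.
Then
\begin{equation}\label{eqlengths}
R\leq\sum_{j=1}^R|\beta_j|\leq t_m-t_0+2Lm.
\end{equation}

The \textit{skeleton} $\Sigma$ of $(\omega,t_0,\dots,t_m)$ consists of the two paths $\omega[0,t_0]$ and $(g_m^-)^{-1}\omega[t_m,n]$, the element $g_0^-$, the integers $r_i$, the elements $J_i$, and the lengths of the paths $\alpha_{t_i}^\pm$.
By~(\ref{eqjunction}), the skeleton and the sequence $(\beta_j)$ determine $(\omega,t_0,\dots,t_m)$.
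Let $\mathcal E_\Sigma$ be the set of sequences $(\beta_1,\dots,\beta_R)$ which arise with skeleton $\Sigma$, and let $|\Sigma|$ be the total length of the two paths in $\Sigma$.
By~(\ref{eqapriori}), $z_c^{|\beta|}\leq\nu(\beta)$.
Since $z_c\leq1$, (\ref{eqlengths}) yields the gluing inequality
\begin{equation}\label{eqgluing}
\binom{\lceil cn\rceil}{m+1}a_nz_c^n\leq z_c^{-2Lm}\sum_\Sigma z_c^{|\Sigma|}\,\nu^{\otimes R}(\mathcal E_\Sigma).
\end{equation}

\subsection{Survival of cut times}
When $R$ is large, the bridges $B_i$ have many cut times, whereas $\omega$ has at most two.
We show that this is unlikely.

\begin{proposition}\label{propsurvival}
For every $\delta\in(0,1)$, there exist $\epsilon_1,\kappa_1>0$ such that for large enough $n$, every skeleton with $m\leq\epsilon_1n$ and $R>\delta n$ satisfies $\nu^{\otimes R}(\mathcal E_\Sigma)\leq\ee^{-\kappa_1n}$.
\end{proposition}

\begin{proof}
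Let $T\geq L+N$ be an integer, to be chosen large in terms of $\delta$, and let $\epsilon_1=\delta/(4T)$.
A \textit{block} is a set of $2T$ consecutive factors of a single bridge $B_i$.
Since $\sum\lfloor r_i/(2T)\rfloor\geq R/(2T)-m$, we can choose $k=\lceil\delta n/(4T)\rceil$ disjoint blocks, in a way that only depends on $\Sigma$.
We number them in order.
If block $j$ is in $B_i$, let $G_j'$, $G_j$ and $G_j''$ be the frames of $g_{i-1}^-B_i$ at its beginning, middle and end, obtained by multiplying $g_{i-1}^-$ by the successive increments.
Thus $G_j'^{-1}G_j$ and $G_j^{-1}G_j''$ are the products of the first $T$ and of the last $T$ increments of the block.

Assume that $\mathcal E_\Sigma$ occurs and let $\omega$ be the corresponding walk.
Since $T\geq L+N$, the element $G_j$ is a frame of $\omega$ at some time $\tau_j$, which is a cut time of $\omega[t_{i-1},t_i]$.
Moreover, $\tau_{j+1}\geq\tau_j+2N$.
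Let $u_j$ be the first time $u\geq\tau_j+N_0$ with $\omega_u\notin G_jX^+$, or $u_j=\infty$ if there is none.
Note that $u_j>t_i$.
Say that $j$ is \textit{spoiled by the future} if $u_j<\infty$, and \textit{spoiled by the past} if $\omega_u\notin G_jX^-$ for some $u\leq\tau_j-N_0$.
If $j$ is not spoiled, then $\tau_j$ is a cut time of $\omega$.
So for $k\geq6$, at least $k/3$ blocks are spoiled by the future or at least $k/3$ are spoiled by the past.
We bound the probability of the first event.
The second one is treated in the same way, reversing time and exchanging the roles of $X^+$ and $X^-$.

\medskip
There are too many possibilities for the map $j\mapsto u_j$ to use a union bound directly.
We therefore single out \textit{regular} blocks, by induction on $j$.
The \textit{predecessor} of $j$ is the largest regular $j'<j$ with $u_{j'}\geq\tau_j+N_0$, if there is one.
We declare $j$ regular unless it has a predecessor $j'$ and $G_{j'}o\notin G_jX^-$.

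Suppose that $j$ is regular with predecessor $j'$.
Since $\tau_{j'}+N_0\leq\tau_j<u_{j'}$, we have $G_jo\in G_{j'}X^+$.
Lemma~\ref{lemmaorder} gives $G_jX^+\subset G_{j'}X^+$, hence $u_j\leq u_{j'}$.
By induction on $j$, any two regular blocks $j'<j$ satisfy
\begin{equation}\label{eqstack}
u_{j'}<\tau_j+N_0\quad\text{or}\quad u_{j'}\geq u_j.
\end{equation}

Define the \textit{type} of the configuration to be the sequence $(\tau_j)$, the set of regular blocks, and the multiset of the values $u_j$ for regular $j$.
By~(\ref{eqstack}), if $j$ is the last regular block, then $u_j$ is the smallest element of the multiset which is at least $\tau_j+N_0$.
Removing it and iterating, we see that the type determines $u_j$ for every regular $j$.
It thus also determines all predecessors.
The number of types is at most
$$\binom{n+1}{k}\,2^k\binom{n+1+k}{k}\leq(CT/\delta)^{2k}.$$

\medskip
Fix a type which occurs with at least $k/3$ blocks spoiled by the future.
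Either at least $k/6$ blocks are not regular, or at least $k/6$ regular blocks have $u_j<\infty$.

Consider the first case.
If $j$ is not regular and $j'$ is its predecessor, let $y_j=G_j'^{-1}G_{j'}o$.
By~(\ref{eqjunction}), $y_j$ is a function of the factors preceding block $j$.
We have $(G_j'^{-1}G_j)^{-1}y_j\notin X^-$.
By Lemma~\ref{lemmaextension}, this event has conditional probability at most $C\ee^{-\kappa_0T}$ given these factors.
Revealing the factors from first to last, we bound the probability of the type by $(C\ee^{-\kappa_0T})^{k/6}$, provided that $C\ee^{-\kappa_0T}\leq 1$.

Consider the second case, and let $j$ be a regular block in $B_i$ with $u_j<\infty$.
By~(\ref{eqjunction}), the path $G_j''^{-1}\omega[t_i,n]$ is a function of $\Sigma$ and of the factors following block $j$.
Since $u_j>t_i$, the vertex $y_j=G_j''^{-1}\omega_{u_j}$ lies on this path, $n-u_j$ steps before its end.
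So $y_j$ is a function of these factors, and we set $y_j=o$ for sequences where this recipe is meaningless.
We have $G_j^{-1}G_j''y_j\notin X^+$.
Revealing the factors from last to first and using Lemma~\ref{lemmaextension}, we get the same bound.

Summing over types,
$$\nu^{\otimes R}(\mathcal E_\Sigma)\leq2\,(CT/\delta)^{2k}\big(C\ee^{-\kappa_0T}\big)^{k/6}.$$
For $T$ large enough this is at most $\ee^{-k}$, and we take $\kappa_1=\delta/(4T)$.
\end{proof}

We can now prove Theorem~\ref{thmgap}.

\begin{proof}
We sum over skeletons in~(\ref{eqgluing}).
The two paths of $\Sigma$ contribute at most $C\big(\sum_{j\leq n}c_jz_c^j\big)^2=\ee^{o(n)}$.
Given these paths, there are boundedly many choices for $g_0^-$, for each $J_i$ and for each length.
So there is a constant $C_1\geq1$ such that for fixed $r_1,\dots,r_m$,
$$z_c^{-2Lm}\sum_\Sigma z_c^{|\Sigma|}\leq C_1^m\ee^{o(n)}.$$
Let $\delta=c/(2C_1)$ and let $\epsilon_1,\kappa_1$ be given by Proposition~\ref{propsurvival}.
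Take $m=\lceil\epsilon n\rceil$, with $\epsilon<\min(\epsilon_1,c/4)$ and $n$ large.

The number of sequences $(r_i)$ with $R\leq\delta n$ is
$$\binom{\lfloor\delta n\rfloor}{m}\leq\Big(\frac\delta c\Big)^m\binom{\lceil cn\rceil}{m}\leq\Big(\frac\delta c\Big)^m\binom{\lceil cn\rceil}{m+1}.$$
For those, we bound $\nu^{\otimes R}(\mathcal E_\Sigma)$ by 1.
By~(\ref{eqlengths}), there are at most $\binom{n+2Lm}{m}$ other sequences, to which we apply Proposition~\ref{propsurvival}.
We obtain
$$a_nz_c^n\leq\ee^{o(n)}\left[2^{-m}+\Big(\frac{C_1\ee\,(n+2Lm)}{m}\Big)^m\ee^{-\kappa_1n}\right].$$
For $\epsilon$ small enough, the second term in the bracket is at most $\ee^{-\kappa_1n/2}$.
Both terms are then exponentially small in $n$.
\end{proof}

\section{Description of the infinite walk}\label{Sectioninfinite}
We now prove Theorems~\ref{thmcounting} and~\ref{thminfinite}.

\subsection{Aperiodicity}
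We first rule out oscillations of $c_n/\mu^n$.

\begin{proposition}\label{propaperiodic}
The greatest common divisor $q$ of the lengths of irreducible bridges is $1$.
\end{proposition}

\begin{proof}
The integer $q$ divides the difference of any two cut times of a self-avoiding path.
By Lemma~\ref{lemmastandard}, $q$ divides $\ell$, and $\phi\equiv\phi'\pmod q$ for every standard path.

By transitivity, for $0\leq i<\ell$, there exists $g_i$ with $g_i\gamma_i=o$.
By Lemma~\ref{lemmadisjointline}, some line $g\gamma$ is disjoint from all the lines $g_i\gamma$.
Let $\xi$ be a shortest path from $o$ to $g\gamma$, of length $m$, ending at $g\gamma_t$.
It cannot meet both $g_i\gamma(-\infty,i)$ and $g_i\gamma(i,+\infty)$.
Indeed, two such intersection points, at distances $s,s'\geq1$ from $o$, would be at distance both $|s-s'|$ and $s+s'$ from each other.

If $\xi$ misses the first half, then $g_i\gamma(-\infty,i]$, $\xi$ and $g\gamma[t,+\infty)$ form a standard path, so $i\equiv t-m\pmod q$.
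Otherwise, $g\gamma(-\infty,t]$, the reverse of $\xi$ and $g_i\gamma[i,+\infty)$ form a standard path, so $i\equiv t+m\pmod q$.
Thus every residue modulo $q$ is $t-m$ or $t+m$, and $q\leq2$.
These two integers have the same parity, so $q\neq 2$.
\end{proof}

\subsection{Counting and convergence}
We start with Theorem~\ref{thmcounting}.

\begin{proof}
Heads, tails and irreducible bridges have at most two cut times.
By Theorem~\ref{thmgap}, the four series $\Fun,\Fh,\Fi,\Ft$ converge in a disk of radius larger than $z_c$.
The left-hand side of~(\ref{eqrenewal}) has radius of convergence $z_c$.
Together with~(\ref{eqapriori}), this forces $\Fi(z_c)=1$ and $\Fh(z_c)\Ft(z_c)>0$.
Hence $\nu(\beta)=z_c^{|\beta|}$, and $|\beta|$ has an exponential moment under $\nu$.
Let $\bar m=z_c\Fi'(z_c)$ be its mean.

By Proposition~\ref{propaperiodic}, $z_c$ is the only zero of $1-\Fi$ in the closed disk of radius $z_c$, hence in a slightly larger disk, and it is simple.
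Subtracting the polar part from~(\ref{eqrenewal}) and using Cauchy's estimates, we get the result with
$$A=\Fh(z_c)\Ft(z_c)/\bar m.$$
Finally, $A\geq1$ since $c_n\geq\mu^n$.
\end{proof}

We now prove Theorem~\ref{thminfinite}.

\begin{proof}
Choose a head $\eta$ with probability $z_c^{|\eta|}/\Fh(z_c)$ and, independently, i.i.d.\ bridges $\beta_1,\beta_2,\dots$ of law $\nu$.
Their concatenation is self-avoiding by Lemma~\ref{lemmagluing}.
We let $\PP_\infty$ be its law.

Let $b_j$ be the coefficient of $z^j$ in $\Ft/(1-\Fi)$.
As above, $b_j=\Ft(z_c)\bar m^{-1}\mu^j(1+O(\ee^{-\kappa j}))$.
Consider a sequence $\xi$ made of a head and irreducible bridges, stopped as soon as its total length $t$ is at least $n-w$.
It determines $(\omega_0,\dots,\omega_{n-w})$.
If $t\leq n-w/2$, the probabilities that the decomposition of the walk begins with $\xi$ satisfy
$$\PP_n(\xi)=\frac{b_{n-t}}{c_n}=\frac{z_c^t}{\Fh(z_c)}\big(1+O(\ee^{-\kappa w/2})\big)=\PP_\infty(\xi)\big(1+O(\ee^{-\kappa w/2})\big).$$
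Under $\PP_\infty$, if $t>n-w/2$, then either $|\eta|>w/2$, or for some $i\geq1$ a bridge of length greater than $w/2+i$ begins at time $n-w-i$.
This has probability $O(\ee^{-\kappa w})$.
The events $\xi$ are disjoint, so the bound on the total variation follows.
\end{proof}

\section{Fluctuations of the distance}\label{SectionCLT}
This last section contains the proof of Theorem~\ref{thmCLT}.
Given irreducible bridges $\beta_1,\beta_2,\dots$, set
$$G_r=g(\beta_1)\cdots g(\beta_r),\qquad x_r=G_ro,\qquad S_r=|\beta_1|+\dots+|\beta_r|,$$
and for $i\leq k\leq j$,
$$\Psi_{i,k,j}=d(x_i,x_k)+d(x_k,x_j)-d(x_i,x_j)\geq0.$$

\subsection{Deviation inequalities}
The distance is not additive at cut times, but we show that the defect $\Psi$ has exponential tails.

\begin{lemma}\label{lemmaslabs}
Any path from $x_i$ to $x_j$ contains at least $(j-i)/N_0-2$ disjoint subpaths, associated with distinct indices $i<l<j$, such that $0\leq h_{G_l}<3\theta$ on the subpath of index $l$ and the values of $h_{G_l}$ at its endpoints differ by more than $\theta$.
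\end{lemma}

\begin{proof}
Use the indices $l\in\{i+N_0,i+2N_0,\dots\}$ with $l\leq j-N_0$.
Then $x_i\in G_lX^-$ and $x_j\in G_lX^+$.
Take the subpath strictly between the last time at which $h_{G_l}<0$ and the first subsequent time at which $h_{G_l}\geq3\theta$.
By (H2), it starts with $h_{G_l}<\theta$ and ends with $h_{G_l}\geq2\theta$.
The sets $\{0\leq h_{G_l}<3\theta\}$ are pairwise disjoint by Lemma~\ref{lemmaorder}.
\end{proof}

\begin{proposition}\label{propdeviation}
There exist $\epsilon,C>0$ such that the following holds.
If the bridges $\beta_l$ are independent and each of them either has law $\nu$ or is deterministic of length at most $\ell$, then $\E\,\ee^{\epsilon\Psi_{i,k,j}}\leq C$ for all $i\leq k\leq j$.
\end{proposition}

\begin{proof}
Choose $\epsilon$ and $M$ so that $\E\,\ee^{4\epsilon|\beta_l|}\leq\ee^{2\epsilon M}/2$ for all possible laws of $\beta_l$.
By (H5) and (H1), there is an integer $D$ such that a subpath as in Lemma~\ref{lemmaslabs}, of index $l$ and of length at most $MN_0$, starts within distance $D$ of $x_l$.

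Let $\xi$ be a geodesic from $x_i$ to $x_j$.
Let $i'$ be the largest index in $[i,k]$ and $j'$ the smallest index in $[k,j]$ such that $x_{i'}$ and $x_{j'}$ are within distance $D$ of $\xi$.
Then
$$\Psi_{i,k,j}\leq2d(x_k,\xi)\leq2D+2(S_{j'}-S_{i'}).$$
Join $x_{i'}$ to $x_{j'}$ by a path made of a segment of length at most $D$, a part of $\xi$, and another segment of length at most $D$.
The middle part has length at most $2D+S_{j'}-S_{i'}$.
All but at most $2D+2$ of the subpaths given by Lemma~\ref{lemmaslabs} lie in this middle part, and by the choice of $i'$ and $j'$, those have length greater than $MN_0$.
Hence $S_{j'}-S_{i'}\geq M(j'-i')-C$, and so
$$\ee^{\epsilon\Psi_{i,k,j}}\leq C\sum_{i\leq i'\leq k\leq j'\leq j}\ee^{4\epsilon(S_{j'}-S_{i'})-2\epsilon M(j'-i')}.$$
The expectation of the right-hand side is at most $C\sum2^{-(j'-i')}$, which is bounded.
\end{proof}

\subsection{The invariance principle}
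From now on, the bridges are i.i.d.\ of law $\nu$.
By subadditivity, $\E\,d(x_0,x_r)/r$ converges to its infimum, which we write as $v\bar m$.
We have $v\leq1$, and $v>0$ by Lemma~\ref{lemmaslabs}.
Set
$$Q_{i,j}=d(x_i,x_j)-v(S_j-S_i),\qquad\text{so that}\quad Q_{i,j}=Q_{i,k}+Q_{k,j}-\Psi_{i,k,j}.$$
By Proposition~\ref{propdeviation}, $\E Q_{0,2r}\geq2\E Q_{0,r}-C$.
Since $\E Q_{0,r}=o(r)$, iterating gives
\begin{equation}\label{eqmean}
0\leq\E Q_{0,r}\leq C.
\end{equation}
For $B$ a power of 2, let $\sigma_B^2=\Var(Q_{0,B})/B$.
The same proposition gives $|\sigma_{2B}-\sigma_B|\leq CB^{-1/2}$, so $\sigma_B$ converges to a limit $\sigma_\infty$.
We prove the convergence in Theorem~\ref{thmCLT} with $\sigma^2=\sigma_\infty^2/\bar m$.

\begin{proof}
We write a bar for centered random variables.
Let $\Psi^{(s)}_i$ be the defect at the midpoint of the dyadic interval $[i2^s,(i+1)2^s]$.
With probability tending to 1, all the lengths $|\beta_l|$ and all the defects with indices at most $n+1$ are $O(\log n)$.

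Fix $B=2^{s_0}$.
For $r\leq n$, split $[0,r]$ into $O(\log n)$ dyadic intervals of decreasing lengths, and halve these repeatedly down to length $B$.
Using~(\ref{eqmean}), we get that with probability tending to 1, for all $r\leq n$,
$$Q_{0,r}=\sum_{0\leq i<\lfloor r/B\rfloor}\overline{Q}_{iB,(i+1)B}-\sum_{s>s_0}\ \sum_{0\leq i<\lfloor r/2^s\rfloor}\overline\Psi{}^{(s)}_i+O_B(\log^2n).$$
For fixed $s$, the variables $\overline\Psi{}^{(s)}_i$ are i.i.d.\ with uniformly bounded variance.
By Doob's inequality, the maximum over $r\leq n$ of the double sum has $L^2$ norm at most $\sum_{s>s_0}C\sqrt{n/2^s}\leq C\sqrt{n/B}$.
Donsker's theorem applies to the first sum.
Letting $n$ and then $B$ tend to infinity \cite[Theorem~3.2]{Billingsley}, we see that $(Q_{0,\lfloor nt\rfloor}/\sqrt n)_{t\in[0,1]}$ converges in law to $\sigma_\infty$ times a Brownian motion.

Under $\PP_\infty$, let $r(u)$ be the number of bridges completed by time $u$.
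For $u\leq n$,
$$|d(o,\omega_u)-vu-Q_{0,r(u)}|\leq2|\eta|+2\max_{l\leq n+1}|\beta_l|.$$
Moreover, $r(\lfloor nt\rfloor)/n$ converges to $t/\bar m$ almost surely, uniformly in $t\in[0,1]$.
A random change of time gives the result under $\PP_\infty$.
We transfer it to $\PP_n$ by Theorem~\ref{thminfinite} with $w=\lfloor n^{1/4}\rfloor$, since the last $w$ steps change the distance by at most $w$.
\end{proof}

\subsection{Positivity of the variance}
The last assertion of Theorem~\ref{thmCLT} is given by the two following lemmas.

\begin{lemma}
If $v<1$, then $\sigma>0$.
\end{lemma}

\begin{proof}
The path $\gamma[-N,j\ell+N]$ is a bridge.
Let $k$ be the number of its irreducible factors, which all have length at most $\ell$.
Let $A_i$ be the event that $\beta_{ik+1},\dots,\beta_{(i+1)k}$ are these factors.
The events $A_i$ are independent and have the same probability $\alpha>0$.
On $A_i$, we have $Q_{ik,(i+1)k}=(1-v)j\ell$.
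By~(\ref{eqmean}) and Proposition~\ref{propdeviation}, for $(i+1)k\leq r$,
$$\E[Q_{0,r}\mid A_i]\geq(1-v)j\ell-C,$$
where $C$ does not depend on $i,j,r$.
Fix $j$ so large that this is at least $\E Q_{0,r}+1$ for all $r$.
The covariance of $Q_{0,r}$ and $\mathbf 1_{A_i}$ is then at least $\alpha$.
Bessel's inequality yields $\Var(Q_{0,r})\geq\alpha\lfloor r/k\rfloor$, so $\sigma_\infty>0$.
\end{proof}

\begin{lemma}
If $v=1$, then $X$ is a tree.
\end{lemma}

\begin{proof}
If $v=1$, then $\E\,d(x_0,x_r)\geq\E S_r$, so $d(x_0,x_r)=S_r$ for every sequence of irreducible bridges.
By Lemma~\ref{lemmastandard}, every standard path is a geodesic.
Assume that some edge $xy$ lies on a cycle.

An \textit{ear} of a path $\zeta$ is a self-avoiding path, other than an edge of $\zeta$, which joins two distinct vertices of $\zeta$ and has no other vertex on $\zeta$.
We claim that some standard path has an ear.
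If a standard path contains the edge $xy$, the rest of the cycle contains an ear.
Otherwise, choose a line through $x$ and a line through $y$.
They must meet, for if not we could combine them into a standard path containing $xy$.
Being geodesics which do not contain this edge, they do not pass through $y$ and $x$ respectively.
The edge $xy$ followed by a part of the second line is then an ear of the first one.

So let $\xi$ be an ear of a standard path $\zeta$, from $\zeta_s$ to $\zeta_t$, $s<t$.
Substituting $\xi$ for $\zeta[s,t]$ gives another standard path $\zeta'$.
Both are geodesics, so $\xi$ has length $t-s\geq2$.
Let $\mathcal C$ be the cycle $\xi\cup\zeta[s,t]$ and let $w$ be an interior vertex of $\xi$.

Joining two disjoint lines by a shortest path, we find three self-avoiding rays which only share their origin and which eventually follow lines, forward or backward.
By transitivity, we can place their origin at $w$.
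One of them, say $\rho$, avoids $\zeta_s$ and $\zeta_t$.
Stop $\rho$ at its first visit to $\zeta\setminus\mathcal C$, if there is one, and let $w'$ be its last vertex on $\mathcal C$.
Up to exchanging $\zeta$ and $\zeta'$, $w'$ is an interior vertex of $\xi$.

Suppose that $\rho$ stops at $\zeta_u$ with $u>t$, or that it never stops and ends forward along a line.
Follow $\zeta$ up to $\zeta_t$, go back along $\xi$ to $w'$, follow $\rho$, and in the first case continue along $\zeta[u,+\infty)$.
This standard path takes more than $t-s$ steps from $\zeta_s$ to $w'$, although $d(\zeta_s,w')<t-s$.
This is a contradiction.
The remaining cases are symmetric, reversing time.
\end{proof}

\end{document}
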